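\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{de}[thm]{Definition}
\def\C{{\mathbb C}}
\def\R{{\mathbb R}}
\DeclareMathOperator{\inter}{int}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\supp}{supp}

\begin{document}
\title{A topological h-cobordism theorem for Stein manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Floer theory shows that the h-cobordism theorem fails for Stein manifolds in the smooth category. We prove that it holds in the topological category. If a Stein cobordism of complex dimension $n\ge3$ is diffeomorphic to a product, then it has a topological product structure that is smooth, with strictly pseudoconvex levels, away from a single point. More generally, on a Stein domain of dimension $n\ge3$, every Morse function with indices at most $n$ is topologically isotopic to a function all of whose sublevel sets are Stein. The complex structure is not deformed and the domain is not shrunk. Consequently, every Stein manifold homeomorphic to $\R^{2n}$, $n\ge3$, is exhausted by a continuous family of concentric Stein topological balls, and the contact structure of a hypersurface can change during a topologically pseudoconvex isotopy.
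\end{abstract}
\maketitle

\section{Introduction}

Smale's h-cobordism theorem says that in high dimensions, critical points that cancel algebraically can be canceled geometrically \cite{Mi}. There are two well-known settings in which analytic invariants contradict this principle. The first is the theory of 4-manifolds. There, Donaldson \cite{D} disproved the smooth h-cobordism theorem, although Freedman \cite{F} had proved the topological one. The second is the theory of Stein manifolds. Eliashberg \cite{E1} showed that in complex dimension $n\ge3$, the existence of Stein structures is governed by handle theory, and he asked \cite{E2} whether the handles of a given Stein manifold can be simplified as far as its smooth topology allows. Seidel and Smith \cite{SS} showed by Floer theory that they cannot. We now know that for each $n\ge3$, infinitely many Stein structures on the $2n$-ball require critical points other than a minimum \cite{Mc}, \cite{AS}. Gompf \cite{G1} connected the two settings, using Freedman's work to show that the gauge-theoretic obstructions to constructing Stein surfaces disappear under topological isotopy. The purpose of this paper is to show that topological isotopy also removes the Floer-theoretic obstructions in higher dimensions.

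The smooth problem is well understood. Cieliebak and Eliashberg \cite{CE} proved an h-cobordism theorem for the {\em flexible} Stein structures, those whose $n$-handles are attached along loose Legendrian links in the sense of Murphy \cite{Mu}. Lazarev \cite{La} then showed that an arbitrary Weinstein structure with $n\ge3$ can be deformed into a flexible one followed by two extra handles, of indices $n-1$ and $n$. By the examples above, this is optimal. We start from Lazarev's result and remove the last two critical points, at the cost of smoothness at one point.

To state the results, define a {\em Stein cobordism} to be a compact, connected complex manifold $W$ with boundary $\partial_-W\sqcup\partial_+W$ that admits a strictly plurisubharmonic Morse function. Morse functions on $W$ are always required to have $\partial_-W$ and $\partial_+W$ as their lowest and highest levels, both regular. We allow $\partial_-W$ to be empty, in which case $W$ is a {\em Stein domain}. We say that a homeomorphism is {\em smooth away from} a closed set if it restricts to a diffeomorphism on the complement of that set.

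\begin{thm}\label{hcob}
Let $W$ be a Stein cobordism of complex dimension $n\ge3$ that is diffeomorphic to $[0,1]\times M$. Then there is a homeomorphism $W\to[0,1]\times M$, smooth away from one point $p$, such that the preimage of every $\{t\}\times M$ is strictly pseudoconvex away from $p$.
\end{thm}

This is the simplest case of a statement about arbitrary handle decompositions. Let $H_\psi$ denote the Levi form of a smooth function $\psi$. We call $\psi$ {\em level-convex} if $H_\psi$ is positive definite on $\ker\partial\psi$ at each point. That is, its levels are strictly pseudoconvex at regular points, and it is strictly plurisubharmonic at critical points. The condition is preserved by increasing diffeomorphisms of the target. On a compact set, it is equivalent to strict plurisubharmonicity of $e^{C\psi}$ for large $C$.

\begin{thm}\label{main}
Let $W$ be a Stein cobordism of complex dimension $n\ge3$, and let $f$ be any Morse function on $W$ whose indices are at most $n$. Then there is a homeomorphism $h$ of $W$, isotopic to the identity and smooth away from one interior point $p$, such that $u=f\circ h$ is level-convex on $W-\{p\}$. If $W$ is a Stein domain, then for every $t<\max u$, the open set $\{u<t\}$ is Stein and $\{u\le t\}$ has a Stein neighborhood system.
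\end{thm}

\noindent The bound on the indices is necessary for level-convexity. Thus, it is the only constraint that a Stein structure places on its pseudoconvex handle decompositions in the topological category. There is no hypothesis on the fundamental group.

Gompf's Stein onions \cite{G1} are mapping cylinders in complex surfaces whose sublevel sets are Stein for a Cantor set of parameter values. They are made by isotoping a handlebody into itself, which changes its complex structure. In Theorem~\ref{main}, every sublevel set is Stein and the complex manifold is prescribed. This is most striking for Euclidean space, where we can also allow infinite type.

\begin{cor}\label{euc}
Let $X$ be a Stein manifold homeomorphic to $\R^{2n}$, $n\ge3$. Then there is a homeomorphism $\R^{2n}\to X$, smooth away from a closed discrete set, sending every open ball centered at $0$ onto a Stein open subset. If $X$ has an exhausting, strictly plurisubharmonic Morse function with finitely many critical points, one nonsmooth point suffices.
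\end{cor}

Following \cite{G1}, call a compact, collared, codimension-0 topological submanifold {\em topologically pseudoconvex} if it has a Stein neighborhood system. Gompf \cite{G2} shows in complex dimension 2 that the homotopy class of the boundary contact structure still makes sense in this setting, and raises the issue of how much more contact topology survives. In higher dimensions, we find that the contact structure itself does not survive isotopy.

\begin{cor}\label{contact}
For each $n\ge3$, some Stein $n$-manifold contains a topologically pseudoconvex ball whose boundary has a bicollar with the following property: All other levels are smooth and strictly pseudoconvex, the inner ones are standard contact spheres, and the outer ones are not.
\end{cor}

\begin{proof}
Let $W$ be a Stein ball with nonzero symplectic cohomology \cite{Mc}, \cite{AS}. Then $\partial W$ is not the standard contact sphere \cite[Section~6]{Se}. Apply Theorem~\ref{main} to a function with only one critical point. (The proof places $p$ above the minimum.) By Gray's Theorem, the levels below $p$ are standard and those above $p$ are contactomorphic to $\partial W$.
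\end{proof}

\noindent For comparison, Nemirovski, Reppekus and Shcherbina \cite[Theorem~5.11]{NRS} show that a domain with $C^1$ boundary and holomorphically convex closure can be made strictly pseudoconvex by a small isotopy.

The reason for Theorem~\ref{main} is that the trajectories joining two critical points form a 1-complex, and arcs are flexible in contact manifolds of dimension at least 5. We use this to move the interaction of Lazarev's two handles into an arbitrarily small region, in which they cancel smoothly. Repeating the process inside that region shrinks them to a point. Squeezing 1-complexes into small balls is a basic device of Freedman theory, and Gompf uses it in \cite[Section~4]{G1} to construct core disks with one nonsmooth point. Our argument is also similar in spirit to the collapse of an invariant tree by Buhovsky, Humili\`ere and Seyfaddini \cite{BHS}. The difficulty here is to carry out the squeezing in a fixed complex structure while keeping every level pseudoconvex.

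Two questions remain open. First, we prove that the levels of $u$ are pseudoconvex, but not that $u$ can be chosen plurisubharmonic near $p$. Second, we do not know whether the Cantor set in Gompf's 2-dimensional onions can be replaced by an interval. We do show that Theorem~\ref{main} as stated is false for the unit ball in $\C^2$ (Proposition~\ref{dim2}).

Section~\ref{Lower} contains the analytic tool, and Section~\ref{Boxes} the shrinking construction. Theorems~\ref{hcob} and~\ref{main} are proved in Section~\ref{Cob}. Section~\ref{Euc} treats Euclidean spaces and dimension 2. Everything is smooth unless otherwise indicated, and $J$ denotes the complex structure.

\section{Lowering level-convex functions}\label{Lower}

We will modify functions by pushing them down along totally real submanifolds. This is a version of Eliashberg's method for surrounding a handle \cite{E1}, \cite[Chapters~4, 8 and 10]{CE}, and the profile $F$ below is of the type he introduced. Since we need both local support and freedom to move a critical point, we give a direct proof. Let $\psi$ be a level-convex function on a Stein cobordism $W$ of complex dimension $n$.

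\begin{de}
A totally real $n$-dimensional submanifold $L\subset\inter W$ (without boundary, and not necessarily closed) is {\em adapted} to $\psi$ if $d\psi\circ J=\kappa\,d\psi$ on $TL$ for some smooth function $\kappa$ on $L$, and each critical point of $\psi|L$ is a nondegenerate local maximum.
\end{de}

\noindent If $\psi|L$ has no critical points, then $L$ is adapted exactly when it intersects the levels of $\psi$ in Legendrian submanifolds. (Such an $L$ is automatically totally real.) Thus, the trace of a Legendrian isotopy through successive levels is adapted.

We call a smooth function $w\ge0$ {\em flat} if it vanishes to infinite order at each of its zeroes. Then $|dw|^2/w\to0$ as $w\to0$, uniformly on compact sets. (If $|D^2w|\le\epsilon$ near the zero set, Taylor's formula and $w\ge0$ give $|dw|^2\le2\epsilon w$ on a smaller neighborhood.)

\begin{lem}\label{lower}
Let $L$ be adapted to $\psi$, and let $g=\psi|L-w$, where $w\ge0$ is flat with compact support. Suppose each critical point of $g$ is a nondegenerate local maximum. Then for every neighborhood $O$ of $\supp w$ in $W$, there is a level-convex function $\psi'$ such that
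\begin{itemize}
\item[a)] $\psi'=\psi$ outside a compact subset of $O$,
\item[b)] $\psi'|L=g$, and $L$ is adapted to $\psi'$,
\item[c)] off $L$, the functions $\psi'$ and $\psi$ have the same critical points and agree near them, and
\item[d)] on $L$, the critical points of $\psi'$ are those of $g$, and they are nondegenerate of index $n$.
\end{itemize}
\end{lem}

\begin{proof}
After replacing $\psi$ and $g$ by $e^{C\psi}$ and $e^{Cg}$, we can assume $\psi$ is strictly plurisubharmonic. (The function we construct stays positive when the tube below is thin, so we can take its logarithm at the end.) Let $P\subset L\cap O$ be a compact neighborhood of $\supp w$ in $L$.

We first choose a tubular neighborhood on whose fibers $\psi$ increases radially. The bundle $\nu=\{JV-\kappa V\mid V\in TL\}$ is complementary to $TL$, and $d\psi$ vanishes on it. At a critical point of $\psi|L$, differentiating this last relation shows that $\nu$ and $TL$ are orthogonal for the Hessian of $\psi$. A subspace on which that Hessian is nonpositive contains no complex line, so has dimension at most $n$. Since the Hessian is negative definite on $TL$, it must be positive definite on $\nu$. Now take a tubular projection with fibers tangent to $\nu$, and follow it by the downward gradient flow of $\psi|L$ for time $C\,\mathrm{dist}(\cdot,L)^2$. For large $C$, we obtain a projection $\pi$ such that $\psi-\psi\circ\pi$ has positive definite Hessian on the fibers over $P$. Identify $\pi$ with the projection of a Euclidean vector bundle. Let $s$ be the fiber norm, $\rho=s^2$, and $R=s\,\partial/\partial s$. Then $R\psi>0$ for small $s>0$ over $P$.

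Next we construct the function to be used near $L$. Set
$$e=(w\circ\pi)(1-A\rho),\qquad u_2=\psi-e .$$
Along $L$ we have $H_{u_2}=H_\psi-H_{w\circ\pi}+AwH_\rho$. The form $H_\rho$ is positive definite there since $L$ is totally real, and $H_{w\circ\pi}$ vanishes where $w$ does. Thus, for large $A$, the function $u_2$ is strictly plurisubharmonic along $P$. Fix such an $A$. Choose $s_1>0$ so that the tube $T=\{\pi\in P,\ s\le2s_1\}$ lies in $O$ and intersects $L$ only in $P$, and so that on $T$ the forms $H_{u_2}$ and $H_\rho$ are positive definite, $A\rho<1$, and $R\psi>0$ off $L$. Then $e\ge0$ is flat, and $Ru_2>0$ on $T-L$.

Farther from $L$, we use $u_1=\psi+F(s)$. Here $F$ vanishes for $s\ge s_1$, its derivative $K=F'$ is positive on $(0,s_1)$, and $F\to-\infty$ as $s\to0$. Clearly $Ru_1>0$ on $T-L$. We must choose $F$ so that $u_1$ is level-convex. For $G(v)=H_\rho(v)-2|\partial s(v)|^2$, we have
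\begin{equation}\label{levi}
H_{u_1}(v)=H_\psi(v)+\frac{K}{2s}\,G(v)+K'|\partial s(v)|^2.
\end{equation}
At each point of $P$ there are holomorphic coordinates $z=x+iy$ in which $TL=\R^n$ and $\rho=|y|^2+O(|z|^3)$. On the fiber over that point, with $\tau=y/|y|\in\R^n$, we have
\begin{equation}\label{model}
ds=\tau\cdot dy+O(s),\qquad G(v)=\tfrac12\bigl(|v|^2-|\tau\cdot v|^2\bigr)+O(s)|v|^2,
\end{equation}
uniformly over $P$. In particular, $G/s$ is bounded below. Thus, for a sufficiently small constant $K_0>0$, the form (\ref{levi}) is positive definite wherever $0\le K\le K_0$ and $|K'|\le4K_0/s_1$. Fix such a $K_0$.

We claim that there are $c>0$ and $s_0\in(0,s_1/2)$ such that
\begin{equation}\label{claim}
G(v)\ge c|v|^2\quad\text{whenever}\quad 0<s\le s_0,\quad K\ge K_0,\quad \partial\psi(v)+K\partial s(v)=0.
\end{equation}
Otherwise, take a sequence of unit vectors satisfying these conditions, with $s\to0$ and $\limsup G(v)\le0$. Pass to a subsequence for which the points, the vectors $v$ and the directions $\tau$ converge. By (\ref{model}), the limit of $v$ spans the complex line $\C\tau$, where $\tau\in TL$. Then $|\partial s(v)|$ is bounded away from 0, so the numbers $K$ are bounded, and we can assume they converge to some $K_\infty\ge K_0$. The real covector $d\psi+K_\infty\,\tau\cdot dy$ now vanishes on $\C\tau$. Evaluating on $\tau$ gives $d\psi(\tau)=0$, so $d\psi(J\tau)=0$ since $L$ is adapted. Evaluating on $J\tau$ then gives $K_\infty=0$, a contradiction.

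By (\ref{claim}), there is an $\alpha\in(0,1]$ for which $G(v)\ge2\alpha|\partial s(v)|^2$ under the same conditions. When $K$ exceeds a suitable constant $K_1$, this holds with $\alpha$ replaced by 1, since $|\partial s(v)|=|\partial\psi(v)|/K$. Choose $K$ to be smooth and nonincreasing, equal to $K_0$ on $[s_0,s_1/2]$, and decreasing to 0 on $[s_1/2,s_1]$ with $|K'|\le4K_0/s_1$. On $(0,s_0]$, require $-sK'\le\alpha K$ where $K\le K_1$ and $-sK'\le K$ elsewhere, with $K$ a constant multiple of $1/s$ near 0. Then $F\to-\infty$. For $s\le s_0$, the last two terms of (\ref{levi}) have nonnegative sum on $\ker\partial u_1$. Hence, $u_1$ is level-convex on $T-L$.

Finally, we take a smoothed maximum of $u_1$ and $u_2$. Let $m$ be a smooth convex function with $m(t)=0$ for $t\le-1$ and $m(t)=t$ for $t\ge1$, with $m''$ even and increasing on $[-1,0]$. Then $m(t)-t=m(-t)$ and $m'(1-m')\le m''$. For $0<\eta\le1$, let $M_\eta(x,y)=y+\eta\, m((x-y)/\eta)$. Choose a cutoff function $\zeta$ supported in $\inter T$ and equal to 1 near $\{\pi\in\supp w,\ s\le s_1\}$, and define
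$$\psi'=\psi+\zeta\,M_\eta(F(s),-e).$$
Near $L$, this equals $u_2$, so it is smooth. Since $du_2$ vanishes on $\nu$ and $u_2$ has positive definite Hessian on the fibers, conditions (a), (b) and (d) hold.

Where $\zeta$ is locally 1, we have $\psi'=M_\eta(u_1,u_2)$. Then $d\psi'=\theta\,du_1+(1-\theta)du_2$ with $\theta=m'\in[0,1]$, so $R\psi'>0$ off $L$. For $v\in\ker\partial\psi'$ and $D=\partial u_1(v)-\partial u_2(v)$, we have $\partial u_1(v)=(1-\theta)D$ and
$$H_{\psi'}(v)=\theta H_{u_1}(v)+(1-\theta)H_{u_2}(v)+\eta^{-1}m''|D|^2.$$
The points with $\theta>0$ lie in a compact subset of $T-L$ that is independent of $\eta$. On that set, $H_{u_1}+C|\partial u_1|^2$ is positive definite for some $C$. Hence, for $v\ne0$,
$$H_{\psi'}(v)>\bigl(\eta^{-1}m''-C\theta(1-\theta)^2\bigr)|D|^2,$$
and the right side is nonnegative for small $\eta$.

Near each remaining point of $T$, either $e$ or $F$ vanishes identically. There, $M_\eta(F,-e)=\eta\, m(-q/\eta)$, where $q$ is one of the flat functions $-F$ and $e$. This expression is supported in $\{q\le\eta\}$, and it tends to 0 in $C^2$ as $\eta\to0$ because $|dq|^2/q\to0$. For small $\eta$, it also vanishes at those remaining points that have $s\le s_1/2$. Thus, level-convexity and the inequality $R\psi'>0$ off $L$ persist in this region, completing the proof.
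\end{proof}

\section{Shrinking a pair of handles}\label{Boxes}

In this section, $W$ is a Stein cobordism with $n\ge3$. A {\em two-handle function} is a level-convex Morse function $\psi$ on $W$ with exactly two critical points $a$ and $b$, of indices $n-1$ and $n$, such that $0=\psi(a)<\psi(b)$.

Let $Z$ be the gradient of the strictly plurisubharmonic function $e^{C\psi}$ in its own K\"ahler metric. This is a Liouville field whose trajectories are independent of $C$. Its holonomy between levels preserves their contact structures, and the stable manifold of $b$ is adapted to $\psi$, with $\kappa=0$ \cite{CE}. Each level between $a$ and $b$ has dimension $2n-1$. It contains the belt sphere $S\approx S^n$ of $a$, and the Legendrian attaching $(n-1)$-sphere of $b$.

\begin{de}\label{boxdef}
Let $\psi$ be a two-handle function.
\begin{itemize}
\item[a)] We call $\psi$ {\em simple} if, in a level between $a$ and $b$, the attaching sphere has intersection number $\pm1$ with $S$, and is Legendrian isotopic into an open set $Y\supset S$ for which $Y-S$ is simply connected.
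\item[b)] A {\em descending disk} is an adapted open $n$-disk $L$ on which $\psi$ is a proper map to $(0,\psi(b)]$ whose only critical point is $b$.
\item[c)] A {\em box} for $\psi$ is a subset $Q\subset\inter W$ with a diffeomorphism $Q\approx D^{2n-1}\times[\alpha,\beta]$, such that $\psi$ agrees near $\partial Q$ with projection to $[\alpha,\beta]$, and $\inter Q$ contains $a$ and the closure of some descending disk. Its {\em height} is $\beta-\alpha$.
\end{itemize}
\end{de}

\noindent The projection on a box cancels the two critical points smoothly, but it need not be level-convex. The main step of our construction makes boxes small.

\begin{lem}\label{shrink}
Suppose that $\psi$ has a box $Q$, or that $\psi$ is simple and $Q=W$. Then for every neighborhood $U$ of $a$ and $\epsilon>0$, there is a two-handle function that agrees with $\psi$ near $a$ and outside a compact subset of $\inter Q$, and has a box $Q'\subset U$ of height less than $\epsilon$.
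\end{lem}

\begin{proof}
We can assume $U$ is an open ball with closure in $\inter Q$. Let $U'$ be a smaller concentric ball about $a$. Near the level 0 we have $|d\psi|\ge c|\psi|^{1/2}$ for some $c>0$, so segments of $Z$-trajectories in $\{|\psi|\le2t\}$ have length $O(\sqrt t)$. We work in a level $t>0$ so small that $S$ has a tubular neighborhood $V_0$ whose trajectories remain in a compact subset of $U'$ down to level 0.

If $Q$ is a box, let $L$ be a descending disk as in Definition~\ref{boxdef}(c), and let $\Lambda$ be its slice at level $t$. Choose a slightly smaller box $Q_0\subset\inter Q$ whose interior still contains $a$ and $\cl L$. We take $t$ small enough that the unstable disk of $a$ up to level $t$ lies in $\inter Q_0$, and that the above segments lie in $\inter Q$ whenever they intersect $Q_0$. Let $Y$ be the level $t$ of $\inter Q_0$. Then $\psi$ exhibits $Q_0$ as a collar on $D^{2n-1}$ with two handles attached, where $S$ is the belt sphere of the first and $\Lambda$ is the attaching sphere of the second. Since $Q_0$ is a product, $\Lambda\cdot S=\pm1$. Furthermore, $Y-S$ is diffeomorphic to the complement of an $(n-2)$-sphere in an open $(2n-1)$-ball, so it is simply connected. If instead $\psi$ is simple, let $L$ be the stable disk of $b$ above level 0, and Legendrian isotope its slice at level $t$ to a sphere $\Lambda$ in the given $Y$ (transported to this level by $Z$). From here, the two cases proceed identically.

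Our first task is to isotope $\Lambda$ so that it intersects a small tubular neighborhood of $S$ in a single disk. Perturb $\Lambda$ to be transverse to $S$, and choose an embedded arc $\gamma\subset\Lambda$ that passes through all points of $\Lambda\cap S$ and has its endpoints among them. We can assume $V_0\subset Y$. Since $Y-S$ is simply connected and $V_0-S$ is connected, the arcs of $\gamma-S$ can be moved into $\inter V_0-S$ by a compactly supported homotopy in $Y-S$. By general position, this can be an isotopy. The arcs are isotropic of dimension $1<n-1$, so Gromov's h-principle for subcritical isotropic embeddings (the relative form of \cite[Theorem~2.2]{CE2}) gives such an isotopy through isotropic arcs. Extend it to a compactly supported contact isotopy of $Y-S$, and apply this to $\Lambda$. Now $\gamma\subset\inter V_0$.

Choose a much thinner tube about $S$, intersecting $\Lambda$ in one small disk for each point of $\Lambda\cap S$. Each arc of $\gamma$ outside this tube cobounds a half-disk in $\inter V_0$ with an arc on the boundary of the tube. Since $n\ge3$, general position makes the half-disks disjointly embedded outside the tube, and disjoint from $\Lambda$ except along $\gamma$. Push the tube out across them. The result is a closed tubular neighborhood $V\subset V_0$ of $S$, with boundary transverse to $\Lambda$, for which $\Delta=\Lambda\cap V$ is a regular neighborhood of $\gamma$ in $\Lambda$. In particular, $\Delta$ is a disk. Let $E\subset U'$ be the compact set consisting of $a$ and the $Z$-trajectories descending from $V$ to level 0.

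Next we replace $L$ by an adapted submanifold $L^*$ through the new $\Lambda$. Use $Z$ to identify the contact levels between $t$ and $2t$. The slices of $L$ from level $2t$ down to $t$, followed by the above isotopies, comprise a Legendrian isotopy ending at $\Lambda$. Reparametrize it by $[t,2t]$, so that it is unchanged near $2t$ and stationary near $t$. Let $L^*$ be the union of its trace, the part of $L$ above level $2t$, and the $Z$-trajectories descending from $\Lambda$ for as long as $\psi>-t$. Then $L^*\subset\inter Q$ is an adapted submanifold. The trajectories through $\Lambda\cap S$ converge to $a\notin L^*$, and $L^*\cap\{\psi\ge0\}$ becomes compact when we add $a$.

We now construct a function $g\le\psi$ on $L^*$ that is negative outside $U'$. Extend $Z|L^*$ from below level $t$ to a gradient-like field $Z^*$ for $\psi|L^*$. Let $\Gamma\subset L^*$ be the union of $b$ and the $Z^*$-trajectories through $\Delta$, truncated at level 0. Note that $E\cap L^*\subset\Gamma$. For small $\eta>0$, the part of $\Gamma$ with $\psi\le t+\eta$ lies in $U'$. The rest is a cone on a disk, with vertex $b$. Hence, there is a diffeomorphism $\theta$ of $L^*$, supported in $\{\psi>t+\eta\}$, with $\theta(\Gamma)\subset U'$. (Narrow the cone toward its axis, then push along the axis.) Choose a function $\lambda$ with $\lambda'>0$ and $\lambda<t+\eta$, such that $\lambda(x)=x$ for $x\le t+\eta/2$ and $\lambda(x)<x$ otherwise. Then
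$$g_1=\lambda\circ\psi\circ\theta^{-1}$$
has the single critical point $\theta(b)$. The difference $\psi-g_1$ is nonnegative and flat, with compact support disjoint from $E$.

Enlarge $\Gamma$ by using a slightly larger disk than $\Delta$ and adding a small superlevel set about $b$. Let $B$ be the image of the result under $\theta$. We can assume $B\subset U'$. The closure $B'$ of $\{g_1\ge0\}-B$ in $L^*$ is compact and disjoint from $\theta(\Gamma)$, and descending trajectories of $\theta_*Z^*$ stay in $B'$ until they reach level 0. Choose a flat function $\chi\ge0$ on $L^*$ that is positive on $B'$ and has compact support disjoint from $\theta(\Gamma)$. Let $g$ be the composite of $g_1$ with the flow of $-\chi\,\theta_*Z^*$ for a large time. Then $g\le g_1$, and $g$ is negative on $B'$, so $\{g\ge0\}\subset B$. The only critical point of $g$ is a nondegenerate maximum, and $\psi-g$ is flat, with compact support disjoint from $E$.

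Apply Lemma~\ref{lower} to $g$, with $O\subset\inter Q-E$. We obtain a two-handle function $\psi'$ that agrees with $\psi$ near $E$. It has the descending disk $L'=\{g>0\}\subset L^*$, whose closure lies in $U'$. In particular, $\psi'$ has no critical points on the shell $\cl U-U'$. Fix a gradient-like field there. Then $\psi'$ changes by at least some $\epsilon'>0$ along each trajectory crossing the shell, and we can assume $\epsilon'<\epsilon$. Apply Lemma~\ref{lower} again, this time composing $g$ with a function like $\lambda$ that is the identity up to a small positive value and is bounded above by $\epsilon'/2$. We can take the support of this modification to be a compact subset of $U'\cap\{\psi'>0\}$. The resulting two-handle function $\psi''$ still has the descending disk $L'$, and its upper critical value is less than $\epsilon'/2$.

It remains to find a box for $\psi''$. Extend the field on the shell to a gradient-like field $X$ for $\psi''$ that equals $Z$ near $a$ and is tangent to $L^*$ along $\{g\ge0\}$. Choose $t'>0$ so small that $\psi''=\psi$ near $E\cap\{\psi\le t'\}$, and so that $X$ and $Z$ determine the same belt sphere $S'$ at level $t'$. The slice $V'$ of $E$ at this level is a tubular neighborhood of $S'$. The slice $\Lambda'$ of $L'$ is the attaching sphere for $X$, and it intersects $V'$ in a copy of the disk $\Delta$. Thus, $\Lambda'\cdot S'=\pm1$, and $\Lambda'-\inter V'$ is also a disk. Thicken this disk to an $(n-1)$-handle, and let $N\subset U'$ be its union with $V'$.

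Let $Q'$ be the closure of the union of $X$-trajectories through $N$, between the levels $-\epsilon'/4$ and $3\epsilon'/4$. These trajectories cannot cross the shell, so $Q'\subset U$. (We take $\epsilon'$ small enough that these levels lie in $\inter W$.) The interior of $Q'$ contains $a$ and $\cl L'$. It is a cobordism with product sides between manifolds $N_-$ and $N_+$, obtained from $N$ by surgery on $S'$ and $\Lambda'$, respectively.

Now $N_-$ is $D^{n+1}\times S^{n-2}$ with an $(n-1)$-handle attached. The attaching sphere in $S^n\times S^{n-2}$ has degree $\Lambda'\cdot S'=\pm1$ over the second factor, so it is homotopic to that factor. It is then isotopic to it by general position, since the ambient dimension is $2(n-2)+2$. Thus, the handle cancels and $N_-\approx D^{2n-1}$. Since $N$ is simply connected and $n\ge3$, so are $N_+$ and $Q'$. The two handles of $Q'$ cancel algebraically, so the h-cobordism theorem \cite{Mi}, relative to the sides, gives a function on $Q'$ without critical points that agrees with $\psi''$ near $\partial Q'$. This exhibits $Q'$ as the required box.
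\end{proof}

We can now cancel the pair topologically.

\begin{thm}\label{cancel}
Let $\psi$ be a simple two-handle function on $W$. Then there is a smooth function $f_1$ without critical points, agreeing with $\psi$ near $\partial W$, and a homeomorphism $h$ of $W$, supported in an interior ball and smooth away from $a$, such that $f_1\circ h$ is level-convex on $W-\{a\}$.
\end{thm}

\begin{proof}
Repeatedly applying Lemma~\ref{shrink} gives two-handle functions $\psi_1,\psi_2,\dots$ with boxes $Q_k$ such that $Q_{k+1}\subset\inter Q_k$, $\bigcap Q_k=\{a\}$, and $\psi_{k+1}=\psi_k$ outside a compact subset of $\inter Q_k$. Let $f_k$ equal the projection on $Q_k$ and $\psi_k$ elsewhere. This has no critical points. Along with the boxes, we construct diffeomorphisms $h_k$ of $W$, starting with the identity $h_1$, such that
$$f_k=f_1\circ h_k,\qquad h_{k+1}=h_k\ \text{outside }Q_k,\qquad \operatorname{diam}h_{k+1}(Q_{k+1})<1/k .$$

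Given $h_k$, write $Q_k=D^{2n-1}\times[\alpha,\beta]$, where $\alpha<0<\beta$. Choose a neighborhood $\Omega$ of $(0,0)$ in $\inter Q_k$ whose image under $h_k$ has diameter less than $1/k$. Then construct $Q_{k+1}$ with height so small that $\{0\}\times f_{k+1}(Q_{k+1})\subset\Omega$. By Cerf's pseudoisotopy theorem \cite{Ce}, the space of functions on $D^m\times[\alpha,\beta]$ that have no critical points and agree with the projection near the boundary is path connected for $m\ge5$. Join $f_k$ to $f_{k+1}$ by such a path $f^r$. Integrating the field $-(\partial f^r/\partial r)\nabla f^r/|\nabla f^r|^2$ gives a diffeomorphism $\Theta$, supported in $\inter Q_k$, with $f_{k+1}=f_k\circ\Theta$. The compact set $\Theta(Q_{k+1})$ lies in $\inter D^{2n-1}\times f_{k+1}(Q_{k+1})$. After following $\Theta$ by a level-preserving radial compression supported in $\inter Q_k$, we can assume it lies in $\Omega$. Set $h_{k+1}=h_k\circ\Theta$.

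The sequence $h_k$ is eventually constant near each point other than $a$, and the nested compact sets $h_k(Q_k)$ intersect in a single point. Thus, the limit $h$ is a homeomorphism supported in $Q_1$ and smooth away from $a$. Outside each $Q_k$, we have $f_1\circ h=f_k=\psi_k$, which is level-convex.
\end{proof}

\section{Stein cobordisms}\label{Cob}

To apply Theorem~\ref{cancel}, we need known results on Weinstein structures. Recall that a strictly plurisubharmonic Morse function $\varphi$, together with its K\"ahler form and gradient, defines such a structure. Our Weinstein homotopies are fixed near $\partial_-W$, and their functions are fixed near $\partial W$. We ignore increasing reparametrizations of the target.

\begin{thm}[Cieliebak--Eliashberg {\cite[Theorem~1.1(b), Chapters~14 and 15]{CE}}]\label{CEthm}\
\begin{itemize}
\item[a)] Suppose the Weinstein structure of a Stein cobordism $(W,J,\varphi)$ is homotopic to a structure $\mathfrak W$ with Morse function $\varphi_1$. Then there is a diffeomorphism $\Phi$, isotopic to the identity rel a neighborhood of $\partial W$, for which $\varphi_1$ is strictly plurisubharmonic with respect to $\Phi^*J$. The resulting Weinstein structure is homotopic to $\mathfrak W$ with the function held fixed.
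\item[b)] For $n\ge3$, a flexible Weinstein structure on a cobordism is homotopic to one with any preassigned Morse function that has indices at most $n$ and agrees with the original near the boundary.
\end{itemize}
\end{thm}

\begin{thm}[Lazarev \cite{La}]\label{Laz}
For $n\ge3$, a connected Weinstein cobordism of dimension $2n$ is homotopic to one that splits along a regular level as $W_0\cup W_1$, where $W_0$ is flexible and $W_1$ consists of an $(n-1)$-handle followed by an $n$-handle, with algebraic intersection number $\pm1$. Moreover, the attaching sphere $\sigma$ of the $(n-1)$-handle lies in a simply connected open set $B\subset\partial_+W_0$, and the $n$-handle is attached within the result of surgering $B$ along $\sigma$.
\end{thm}

Lazarev states this for domains and also applies it to cobordisms; the negative boundary plays no role in the argument. The last sentence is not in his statement, so we recall how it appears in his proof \cite[Section~3]{La}. Order the handles by index. In a ball $B_0$ of the level just below the $n$-handles, introduce a canceling pair of indices $n-1$ and $n$. Let $B_0'$ be the result of surgering $B_0$ by the new $(n-1)$-handle. Slide each old $n$-handle twice over the new one, with opposite signs. Lazarev does this so that the old attaching link becomes loose in $B_0'$, and is smoothly isotopic off the new $(n-1)$-handle with support in $B_0'$. Murphy's h-principle \cite{Mu} gives a Legendrian isotopy with the same support, ending at a link that is loose in the complement of that handle. Its ambient extension moves the attaching sphere of the new $n$-handle, but keeps it in $B_0'$. The old handles can now be attached first, forming $W_0$. We take $B$ to be the complement of their attaching link in $B_0$, identified with a subset of $\partial_+W_0$ by the Liouville flow. It is simply connected since the link has codimension $n\ge3$.

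\begin{prop}\label{split}
Let $(W,J,\varphi)$ be a Stein cobordism with $n\ge3$. Then there is a level-convex Morse function $\psi$, agreeing with $\varphi$ near $\partial W$, and a regular level splitting $W$ as $W_0\cup W_1$, such that
\begin{itemize}
\item[a)] $\psi|W_1$ is a simple two-handle function (up to an additive constant), and
\item[b)] every Morse function on $W_0$ with indices at most $n$ that agrees with $\psi$ near $\partial W_0$ is smoothly isotopic, rel a neighborhood of $\partial W_0$, to a level-convex function.
\end{itemize}
\end{prop}

\begin{proof}
Obtain $\psi$ by applying Theorem~\ref{CEthm}(a) to the homotopy of Theorem~\ref{Laz}. The induced Weinstein structure on $W_0$ is homotopic to a flexible one, so (b) follows from the two parts of Theorem~\ref{CEthm}.

The induced structure on $W_1$ is joined to Lazarev's by a homotopy with fixed function. Parametrize this by $r\in[0,1]$, beginning with Lazarev's structure. By Gray's Theorem and contact isotopy extension, we can identify the lower boundaries so that their contact structure and the isotropic sphere $\sigma$ are independent of $r$. For each $r$, the Liouville flow identifies $\partial_-W_1-\sigma$, as a contact manifold, with the complement of the belt sphere $S_r$ in a middle level. Let $Y_r$ be the union of $S_r$ with the image of $B-\sigma$. Then $Y_r-S_r\approx B-\sigma$ is simply connected.

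Outside compact subsets of the sets $Y_r$, the flows identify the contact middle levels with each other. The relative form of Gray's Theorem extends these identifications to a family of contactomorphisms of the middle levels, beginning at the identity and sending $Y_0$ to $Y_r$. The attaching spheres $\Lambda_r$ also form a Legendrian family, so $\Lambda_1$ is Legendrian isotopic to the image of $\Lambda_0\subset Y_0$. This image lies in $Y_1$. Since $\Lambda_r\cdot S_r$ is constant, (a) follows.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{hcob} and \ref{main}]
Split $W$ by Proposition~\ref{split}. Theorem~\ref{cancel}, applied to $W_1$, gives a function $f_1$ without critical points and a homeomorphism $h_1$ that is smooth away from one point $p$. Extend $h_1$ by the identity over $W_0$. Since it is supported in a ball, it is isotopic to the identity by the Alexander trick.

The function $f_1$ exhibits $W_1$ as a collar of $\partial_+W$. Compressing this collar determines an isotopy class of diffeomorphisms $W\to W_0$. Use one of these to transfer $f$ to $W_0$. After isotopy and reparametrizing the target, the result agrees with $\psi$ near $\partial W_0$. By Proposition~\ref{split}(b), we can isotope it to a level-convex function $f_0$. Then $f_0$ and $f_1$ fit together into a Morse function $f^*$ on $W$. Expanding the collar again shows that, up to reparametrizing the target, $f^*=f\circ h_0$ for a diffeomorphism $h_0$ isotopic to the identity. Let $h=h_0\circ h_1$. Then $u=f\circ h$ is level-convex on $W-\{p\}$. Theorem~\ref{hcob} is the case in which $f$ is the projection of a product.

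Now suppose $W$ is a Stein domain. For $t\ne u(p)$, the set $\{u<t\}$ is locally pseudoconvex in the Stein manifold $\inter W$, so it is Stein \cite{DG}. For $t=u(p)$, it is an increasing union of Stein open subsets of a Stein manifold, so it is again Stein. The sets $\{u<t'\}$ with $t'>t$ form a neighborhood system of $\{u\le t\}$.
\end{proof}

\section{Euclidean spaces and complex surfaces}\label{Euc}

To pass from compact cobordisms to Stein manifolds of infinite type, we first exhaust by smooth, strictly pseudoconvex balls.

\begin{proof}[Proof of Corollary~\ref{euc}]
Since $2n\ge6$, the manifold $X$ is diffeomorphic to $\R^{2n}$. Let $\varphi$ be an exhausting, strictly plurisubharmonic Morse function. If it has finitely many critical points, a large sublevel set is contractible with simply connected boundary, so it is a ball. Apply Theorem~\ref{main} to this ball with $f=|x|^2$, and use the levels of $\varphi$ outside. These fit together smoothly, since the proof of that theorem leaves the levels of $\varphi$ unchanged near the boundary.

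In general, exhaust $X$ by connected components $X_k$ of regular sublevel sets, so that there are smooth balls $D_k$ with $X_k\subset\inter D_k$ and $D_k\subset\inter X_{k+1}$. Each $C_k=X_{k+1}-\inter X_k$ is a Stein cobordism. (On any other components of the $k^{th}$ sublevel set, reparametrize $\varphi$ to lie above the level of $\partial X_k$.)

We claim that $C_k$ has a Morse function with indices at most $n$ for which $\partial D_k$ is a regular level. On $X_{k+1}-\inter D_k$, this is clear since $D_k$ is isotopic to a 0-handle of $X_{k+1}$. The other part, $D_k-\inter X_k$, is simply connected because $X_k$ has a spine of codimension at least 3. Since $X$ is contractible and is built from $X_k$ with handles of index at most $n$, we have $H^i(X_k)=0$ for $i\ge n$. By Alexander duality, $D_k-\inter X_k$ is then $(n-1)$-connected, as is the pair it forms with $\partial D_k$. By Wall \cite{W}, an $m$-dimensional cobordism that is $r$-connected rel one end, $r\le m-4$, can be built on that end without handles of index at most $r$. Apply this with $r=n-1$ and turn the decomposition upside down to prove the claim.

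Split $C_k$ by Proposition~\ref{split}. The upper piece is a smooth collar by Theorem~\ref{cancel}, so we can transfer the above function to the lower piece and make it level-convex. We obtain a smooth, level-convex Morse function on $C_k$ with a regular level that bounds a smooth ball $B_k\supset X_k$ in $X$. These functions fit together with $\varphi|X_1$. Thus, $B_1$ is a Stein domain and each $B_{k+1}-\inter B_k$ is a Stein cobordism diffeomorphic to $[0,1]\times S^{2n-1}$.

Apply the proof of Theorem~\ref{main} to each of these pieces. The resulting functions $f^*$ assemble into an exhausting Morse function on $X$ with a single critical point, which we can identify with $|x|^2$ on $\R^{2n}$. The homeomorphisms $h_1$ have disjoint, locally finite supports, and each has one nonsmooth point. Together they give the required homeomorphism. The sublevel sets are Stein as before.
\end{proof}

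We close by showing that isolated nonsmooth points cannot suffice in the setting of \cite{G1}, even for the simplest Stein surface.

\begin{prop}\label{dim2}
The conclusion of Theorem~\ref{main} fails for some Morse function with indices at most 2 on the unit ball in $\C^2$.
\end{prop}

\begin{proof}
A 2-bridge presentation of the trefoil exhibits its exterior $E$ as a genus-2 handlebody with one 2-handle attached. Another 2-handle, attached along a meridian, cancels a 1-handle, after which the first 2-handle cancels the remaining 1-handle. Take the product with an interval, and let $H_k$ be obtained from $E\times[0,1]$ by adding $k>0$ twists to the framing of its 2-handle. The cancellations are unaffected, so $H_k$ is a regular sublevel set of a Morse function $f$ on $B^4$ with indices at most 2.

The 6-fold cyclic cover of $E$ has $b_2=2$. Fix a nonzero class in its second homology, with coefficients $c_j$ on the lifts of the 2-handle. Represent it in the corresponding cover of $E\times[0,1]$ by a connected surface of some genus $g_0$, intersecting the $j^{th}$ lift in $|c_j|$ parallel core disks. Its self-intersection number is 0. In the cover of $H_k$, the class $\alpha$ with the same coefficients has $\alpha\cdot\alpha=k\sum c_j^2$. Each pair of parallel disks acquires $k$ intersections, and smoothing these gives a surface whose genus $g$ satisfies
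$$2g-2=2g_0-2+k\sum|c_j|(|c_j|-1)=\alpha\cdot\alpha+2g_0-2-k\sum|c_j|.$$
For large $k$, this violates the adjunction inequality $2g-2\ge\alpha\cdot\alpha$ for classes of positive square in a Stein surface \cite{LM}. If Theorem~\ref{main} held for $f$, the interior of the cover would have an orientation-preserving homeomorphism to a Stein surface, smooth away from finitely many points. Our surface can be chosen to miss these points, which is a contradiction.
\end{proof}

\end{document}
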